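\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{stmt}{}[section]
\newenvironment{theorem}{\begin{stmt}{\bf Theorem.}}{\end{stmt}}
\newenvironment{proposition}{\begin{stmt}{\bf Proposition.}}{\end{stmt}}
\newenvironment{lemma}{\begin{stmt}{\bf Lemma.}}{\end{stmt}}
\newenvironment{corollary}{\begin{stmt}{\bf Corollary.}}{\end{stmt}}
\newenvironment{example}{\begin{stmt}{\bf Example.}\rm}{\end{stmt}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\dbar}{\bar\partial}

\title{The Sommese--Van de Ven theorem down to half the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a very ample line bundle on a complex projective manifold $X$ of dimension $n$. We prove that for $a \geq n/2$ the adjoint bundle $K_X+aL$ is spanned if it is nef, and that for $a \geq (n+1)/2$ it is very ample if it is ample. The second bound is sharp in every dimension $n \geq 2$.

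The limit case $a=n/2$ allows us to settle the spannedness problem for the second adjunction mapping in dimension at least four: if $K_X+(n-2)L$ has non-negative Kodaira dimension, the corresponding bundle on the first reduction is spanned. This is known to fail for threefolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$, and let $L$ be a very ample line bundle on $X$. Adjunction theory studies $X$ by means of the bundles $K_X+aL$, where $a$ is a positive integer. If such a bundle is nef, its large multiples are spanned by the basepoint-free theorem. The purpose of this paper is to decide when no multiple is needed. For $a=n-1$ the answer is the classical theorem of Sommese and Van de Ven:

\begin{theorem} \cite{Som79, VdV79, SV87} \label{theoremSV}
Suppose that $n \geq 2$. If $K_X+(n-1)L$ is nef, it is spanned. If it is ample, it is very ample unless $(X,L)$ belongs to one of four families of surfaces.
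\end{theorem}

Suppose now that $n \geq 3$ and $\kappa(K_X+(n-2)L) \geq 0$. Then $(X,L)$ has a {\em first reduction} $(X',L')$: the manifold $X$ is the blow-up $r \colon X \to X'$ of a projective manifold in a finite set, we have $L \simeq r^*L'-F$ with $F$ the exceptional divisor, and $K_{X'}+(n-2)L'$ is nef \cite[Ch.7]{BS95}. The rational map defined by this last bundle is the {\em second adjunction mapping}. Beltrametti and Sommese proved that a very small multiple is enough to remove the base points:

\begin{theorem} \cite[Ch.13]{BS95} \label{theoremBS}
In the situation above, $2(K_{X'}+(n-2)L')$ is spanned.
\end{theorem}

For $n=3$ the factor two is necessary, as shown by a threefold of degree $27$ pointed out by Lanteri, Palleschi and Sommese (cf.\ Example \ref{examplesextic}). To our knowledge it has remained open whether it is necessary for $n \geq 4$; we refer to Sommese's survey \cite{Som97} for the results and problems concerning the second adjunction mapping. The freeness criteria of Ein--Lazarsfeld \cite{EL93a} and Kawamata \cite{Kaw97} do not answer this question, since they need lower bounds on the degrees of $X$ and of its subvarieties. The recent work on Fujita's freeness conjecture \cite{Han26, Ope26} deals with arbitrary ample bundles, but in the range $a \geq n+1$.

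Our first result extends the first half of Theorem \ref{theoremSV} down to half the dimension:

\begin{theorem} \label{theoremspanned}
Let $X$ be a projective manifold of dimension $n$, and let $L$ be a very ample line bundle on $X$. Let $a$ be an integer such that
$$
2a \geq n.
$$
If $K_X+aL$ is nef, it is spanned.
\end{theorem}

The main point is that equality is allowed. For $2a=n=2$ we recover the theorem of Sommese and Van de Ven for surfaces, and $2a=n=4$ is the second adjoint bundle of a fourfold. For $2a=n$ the statement is false if $L$ is only ample and spanned (cf.\ Example \ref{examplesextic}). Our proof also works on the first reduction, where the polarisation need not be very ample:

\begin{theorem} \label{theoremsecond}
Let $X$ be a projective manifold of dimension $n \geq 4$, and let $L$ be a very ample line bundle on $X$ such that $\kappa(K_X+(n-2)L) \geq 0$. Let $(X',L')$ be the first reduction. Then $K_{X'}+(n-2)L'$ is spanned.
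\end{theorem}

Thus the second adjunction mapping is a morphism in every dimension except three. The second half of Theorem \ref{theoremSV} generalises as follows:

\begin{theorem} \label{theoremveryample}
Let $X$ be a projective manifold of dimension $n$, and let $L$ be a very ample line bundle on $X$. Suppose that $A:=K_X+aL$ is nef for an integer $a$ such that $2a \geq n+1$. Then the following holds:
\begin{enumerate}
\item the morphism defined by $|A|$ has connected fibres;
\item if $A$ is ample, it is very ample;
\item if $A$ is not big, the ring $\bigoplus_{m \geq 0} H^0(X,mA)$ is generated in degree one.
\end{enumerate}
\end{theorem}

In particular, if $n \geq 5$ and $K_X+(n-2)L$ is ample, the second adjunction mapping is an embedding.

All these statements follow from a result on multiplication maps. Given line bundles $N_1,N_2$ on $X$ and an integer $j \geq 2$, consider
$$
\mu_j \colon \bigoplus_{\substack{i_1+i_2=j \\ i_1,i_2 \geq 1}} H^0(K_X+N_1+i_1L) \otimes H^0(K_X+N_2+i_2L) \longrightarrow H^0(2K_X+N_1+N_2+jL).
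$$
The known surjectivity results for a single summand, such as those of Ein and Lazarsfeld \cite{EL93b}, ask that $i_1$ and $i_2$ both be of size about $n$. If we allow the whole sum, it is enough that $i_1+i_2$ has this size:

\begin{theorem} \label{theoremmult}
Let $X$ be a projective manifold of dimension $n$, and let $L$ be a very ample line bundle on $X$.
\begin{enumerate}
\item If $N_1$ and $N_2$ are nef, then $\mu_j$ is surjective for every $j \geq n+2$.
\item If $N_1$ and $N_2$ are spanned and $2K_X+(n+1)L$ is pseudoeffective, then $\mu_{n+1}$ is either surjective or zero.
\end{enumerate}
\end{theorem}

The first part is a vanishing theorem on the ruled join of $X$ with itself, where the diagonal is cut out by linear forms. For $j=n+1$ this vanishing theorem can fail if the secant variety of $X$ has dimension at most $2n$, for instance if $X$ is a fourfold in $\PP^8$. In this case we represent the obstruction by harmonic forms, following Enoki \cite{Eno93} and Takegoshi \cite{Tak95}, and we localise it at a general point of $X$ by a Radon transform along the tangent spaces. The map $\mu_{n+1}$ can really be zero with a non-zero target (cf.\ Example \ref{exampleveronese}). We exclude this in our situation by producing a hyperplane section with an isolated singularity that is not a node.

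In Section \ref{sectionexamples} we show that the bound in Theorem \ref{theoremveryample} is sharp for every $n \geq 2$, and that Theorem \ref{theoremspanned} fails whenever $3a \leq n$. We do not know if it holds for $n/3<a<n/2$, and we do not classify the threefolds for which Theorem \ref{theoremsecond} fails.

\begin{center}
{\bf Notation}
\end{center}

The ground field is $\C$ and manifolds are connected. We write line bundles additively. Our references are \cite{BS95} for adjunction theory, \cite{Laz04} for positivity and vanishing theorems, and \cite{Dem12} for hermitian geometry.

Throughout the paper $X$ is a projective manifold of dimension $n$ and $L$ is very ample. We set $V:=H^0(X,L)$ and view $X$ as a submanifold of the space $\PP^s$ of lines in $V^*$. For $x \in X$ we denote by $\TT_x \subset \PP^s$ the embedded tangent space, and by $\widehat T_x \subset V^*$ the vector space of dimension $n+1$ lying over it. The hyperplane section $X_h$ defined by a non-zero $h \in V$ is singular at $x$ if and only if $h$ vanishes on $\widehat T_x$. Such a point is a {\em node} if the Hessian of $h$ at $x$ is non-degenerate.

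The conormal variety is
$$
\Lambda := \{ (x,[h]) \in X \times |L| \ | \ X_h \mbox{ is singular at } x \}.
$$
If $X \neq \PP^s$ it is a projective bundle over $X$ of dimension $s-1$. We denote by $\gamma \colon \Lambda \to |L|$ the second projection, and we say that $X$ is {\em dual defective} if the dual variety $\gamma(\Lambda)$ is not a hypersurface. We will need the following standard fact:

\begin{lemma} \label{lemmadual}
Suppose that $2K_X+(n+1)L$ is pseudoeffective. Then $X$ is not dual defective, and for a general point $(x,[h]) \in \Lambda$ the only singularity of $X_h$ is a node at $x$.
\end{lemma}

\begin{proof}
The hypothesis excludes $X=\PP^s$. If the dual variety has codimension $k+1 \geq 2$, then by \cite[Thm.2.4]{Ein86} the manifold $X$ is covered by lines $\ell$ such that $-2K_X \cdot \ell=n+k+2$. The class $2K_X+(n+1)L$ is negative on these lines, a contradiction. Thus the dual variety is a hypersurface, and the last statement is a consequence of the biduality theorem \cite[Ch.1]{GKZ94}.
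\end{proof}

\section{The ruled join} \label{sectionjoin}

Passing to the ruled join in order to turn the diagonal into a linear section is a classical device, used for instance in the proof of the connectedness theorem \cite{FL81}. We combine it with the method of Bertram, Ein and Lazarsfeld \cite{BEL91} for lifting sections from a subvariety defined by equations of small degree.

Let $p_1,p_2 \colon X \times X \to X$ be the projections and set
$$
J := \PP(p_1^*L \oplus p_2^*L).
$$
We denote by $\zeta$ the tautological bundle, whose direct image on $X \times X$ is $p_1^*L \oplus p_2^*L$, and by $q_1,q_2 \colon J \to X$ the natural maps. A point of $J$ is given by two points $x_1,x_2 \in X$ and vectors $y_1,y_2 \in V^*$ on the corresponding lines, not both zero and taken up to a common scalar. The bundle $\zeta$ is spanned by $V \oplus V$, and the resulting morphism is injective where $y_1$ and $y_2$ are both non-zero. Hence $\zeta$ is nef and big.

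Set $N:=q_1^*N_1+q_2^*N_2$. Since
$$
K_J \simeq q_1^*(K_X+L)+q_2^*(K_X+L)-2\zeta,
$$
the K\"unneth formula shows that $H^0(J,K_J+N+j\zeta)$ is the source of $\mu_j$.

Let $\Delta \subset J$ be the submanifold $\{y_1=y_2\}$. It is the section of $J$ over the diagonal of $X \times X$ defined by the sum map $L \oplus L \to L$. Thus $\Delta \cong X$ has codimension $n+1$, we have
$$
(K_J+N+j\zeta)|_\Delta \simeq 2K_X+N_1+N_2+jL,
$$
and {\em $\mu_j$ is the restriction map from $J$ to $\Delta$}.

The sections $h(y_1)-h(y_2)$ of $\zeta$, where $h \in V$, generate $\sI_\Delta \otimes \zeta$. Indeed their common zeros are the points of $\Delta$, and they generate the ideal because the punctured affine cone over $X$ is a submanifold of $V^* \setminus \{0\}$. Let $b \colon Z \to J$ be the blow-up of $\Delta$, and let $\pi \colon E \to \Delta \cong X$ be the exceptional divisor. Then $[y_1-y_2]$ defines a morphism
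$$
\sigma \colon Z \longrightarrow \PP^s \qquad \mbox{with} \qquad \eta:=\sigma^*\sO_{\PP^s}(1) \simeq b^*\zeta-E.
$$
The differential of $y_1-y_2$ identifies the normal space of $\Delta$ at $x$ with $\widehat T_x$, so $\sigma$ maps the fibre $\pi^{-1}(x)$ isomorphically onto $\TT_x$. Finally we have $K_Z \simeq b^*K_J+nE$, hence
\begin{equation} \label{eqnbasic}
b^*(K_J+N+j\zeta) \simeq K_Z+E+M_j, \quad M_j:=(n+1)\eta+(j-n-1)b^*\zeta+b^*N.
\end{equation}
Therefore $\mu_j$ identifies with the residue map
\begin{equation} \label{eqnresidue}
H^0(Z,K_Z+E+M_j) \longrightarrow H^0(E,K_E+M_j|_E),
\end{equation}
where $K_E+M_j|_E \simeq \pi^*(2K_X+N_1+N_2+jL)$.

\section{Proof of Theorem \ref{theoremmult}}

We first describe the image of a residue map such as \eqref{eqnresidue} when the twisting bundle is only semipositive. For forms with values in a hermitian line bundle we use the sesquilinear pairing $\{\alpha,\beta\}$, given in a local frame of squared norm $e^{-\varphi}$ by $\alpha \wedge \bar\beta\, e^{-\varphi}$. We denote by $D'$ the $(1,0)$-part of the Chern connection.

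\begin{lemma} \label{lemmaharmonic}
Let $Z$ be a compact K\"ahler manifold of dimension $m$, let $E \subset Z$ be a smooth divisor, and let $M$ be a line bundle with a smooth metric of semipositive curvature. Let $I \subset H^0(E,K_E+M|_E)$ be the image of $H^0(Z,K_Z+E+M)$.
\begin{enumerate}
\item If $\Phi$ is a smooth $M$-valued $(m-1,0)$-form such that $D'\Phi=0$, then we have $\int_E \{u,\Phi|_E\}=0$ for all $u \in I$.
\item The orthogonal complement of $I$ for the $L^2$-product is
$$
W:=\{ \Phi|_E \ | \ \Phi \in H^0(Z,\Omega_Z^{m-1} \otimes M), \ D'\Phi=0 \}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u \in H^0(E,K_E+M|_E)$. Gluing local holomorphic extensions with a partition of unity we obtain a smooth section $\tilde u$ of $K_Z+E+M$ with residue $u$, such that $\dbar \tilde u$ is a smooth $M$-valued $(m,1)$-form. The class of this form in $H^1(Z,K_Z+M)$ vanishes if and only if $u \in I$. If $D'\Phi=0$ we have $d\{\tilde u,\Phi\}=\{\dbar\tilde u,\Phi\}$ on $Z \setminus E$. Applying Stokes' formula on the complement of a shrinking tubular neighbourhood of $E$ we get
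\begin{equation} \label{eqnstokes}
\int_Z \{\dbar \tilde u,\Phi\} = \pm 2\pi i \int_E \{u,\Phi|_E\}.
\end{equation}
If $u \in I$ we can choose $\tilde u$ holomorphic. This proves the first statement and the inclusion $I \subset W^\perp$.

Let now $\alpha$ be a harmonic $M$-valued $(m,1)$-form, and let $\Phi:=*\alpha$, a form of type $(m-1,0)$. The equation $\dbar^*\alpha=0$ means $D'\Phi=0$. The curvature term in the Bochner--Kodaira--Nakano identity \cite[Ch.VII]{Dem12} is non-negative on $(m,1)$-forms, so we also have $D'^*\alpha=0$, which means $\dbar\Phi=0$. Thus $\Phi|_E \in W$. For this choice of $\Phi$ the left hand side of \eqref{eqnstokes} is the $L^2$-product of $\dbar\tilde u$ with $\alpha$. Hence if $u \in W^\perp$ the closed form $\dbar\tilde u$ is orthogonal to all harmonic forms, so $u \in I$.
\end{proof}

We apply this to the blow-up $Z$ of Section \ref{sectionjoin} and
$$
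M:=M_{n+1}=(n+1)\eta+b^*N,
$$
where $N_1$ and $N_2$ are spanned. Fix a hermitian product on $V^*$ and smooth semipositive metrics on $N_1$ and $N_2$. We endow $\eta$ with the pull-back of the Fubini--Study metric and $M$ with the product metric. Its curvature $\Theta$ dominates a positive multiple of $\sigma^*\omega_{FS}$.

\begin{lemma} \label{lemmavertical}
Let $\Phi \in H^0(Z,\Omega_Z^{2n} \otimes M)$ be such that $D'\Phi=0$. Write locally $\Phi=\iota_v\Omega$, where $\Omega$ is a generator of $K_Z+M$ and $v$ is a holomorphic vector field. Then $d\sigma(v)=0$.
\end{lemma}

\begin{proof}
We have $\Theta \wedge \Phi=(D'\dbar+\dbar D')\Phi=0$, which is equivalent to $\iota_v\Theta=0$. In particular $\Theta(v,\bar v)=0$, so $\sigma^*\omega_{FS}(v,\bar v)=0$.
\end{proof}

For a smooth function $\rho$ on $\PP^s$ and $x \in X$, denote by $\hat\rho(x)$ the mean value of $\rho$ on $\TT_x$ with respect to the Fubini--Study volume. The next lemma is the key step: it says that the functions $\hat\rho$ detect the points of $X$.

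\begin{lemma} \label{lemmaradon}
Suppose that $2K_X+(n+1)L$ is pseudoeffective. Let $\nu$ be a smooth complex-valued $(n,n)$-form on $X$ such that $\int_X \hat\rho\, \nu=0$ for every smooth real function $\rho$ on $\PP^s$. Then $\nu=0$.
\end{lemma}

\begin{proof}
Let $(x_0,[h]) \in \Lambda$ be a general point, and let $f(x)$ be the squared norm of the linear form $h|_{\widehat T_x}$. For $k \geq 0$ consider
$$
\rho_k([y]) := \frac{|h(y)|^{2k}}{\|y\|^{2k}}.
$$
By unitary invariance we have $\hat\rho_k=c_kf^k$, with a constant $c_k>0$ depending only on $k$ and $n$. Hence $\int_X f^k\nu=0$ for all $k \geq 0$. Summing the exponential series we obtain
\begin{equation} \label{eqnlaplace}
\int_X e^{-tf}\,\nu=0 \qquad \mbox{for all } t>0.
\end{equation}
By Lemma \ref{lemmadual} the smooth function $f \geq 0$ vanishes only at $x_0$. In local coordinates $z_1,\ldots,z_n$ and a local trivialisation of $L$, it is a positive definite hermitian form with smooth coefficients evaluated on $(h,\partial h/\partial z_1,\ldots,\partial h/\partial z_n)$. Since $x_0$ is a node, the partial derivatives are themselves local coordinates. Thus $x_0$ is a non-degenerate minimum of $f$.

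Write $\nu=g\,dV$ with $dV$ a volume form. By Laplace's method $t^n\int_X e^{-tf}\nu$ converges for $t \to \infty$ to a positive multiple of $g(x_0)$. So \eqref{eqnlaplace} yields $g(x_0)=0$. The points $x_0$ are dense in $X$, hence $\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremmult}]
If $j \geq n+2$ and $N_1,N_2$ are nef, the bundle $M_j$ in \eqref{eqnbasic} is nef and big. By the Kawamata--Viehweg theorem we have $H^1(Z,K_Z+M_j)=0$, so \eqref{eqnresidue} is surjective. This proves the first statement.

For the second statement let $I$ be the image of $\mu_{n+1}$, and let $W$ be its orthogonal complement. Take $u \in I$ and $w \in W$. We view them both as sections of $2K_X+N_1+N_2+(n+1)L$ and as $M$-valued top forms on $E$. It is enough to show that $u=0$ or $w=0$.

By Lemma \ref{lemmaharmonic} we have $w=\Phi|_E$ with $\Phi$ holomorphic and $D'\Phi=0$. Let $\rho$ be a smooth real function on $\PP^s$. By Lemma \ref{lemmavertical} we have
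$$
D'\big((\rho \circ \sigma)\Phi\big)=\partial(\rho \circ \sigma) \wedge \iota_v\Omega=v(\rho \circ \sigma)\,\Omega=0.
$$
Thus the first part of Lemma \ref{lemmaharmonic} gives
\begin{equation} \label{eqnorthogonal}
\int_E (\rho \circ \sigma)\,\{u,w\}=0.
\end{equation}

We now integrate along the fibres of $\pi$. Let $u_0$ be a local generator of the bundle $2K_X+N_1+N_2+(n+1)L$. Its restriction to $\pi^{-1}(x) \cong \TT_x$ is the tensor product of a vector in $(K_X+N_1+N_2)_x$ and a non-zero section of the trivial bundle $K_{\TT_x} \otimes \sO_{\TT_x}(n+1)$. Such a section is unique up to a scalar, so the volume form that it defines with the Fubini--Study metric is invariant under the unitary group of $\widehat T_x$. Consequently the positive form $\{u_0,u_0\}$ induces on each fibre a multiple of the Fubini--Study volume, and \eqref{eqnorthogonal} reads
$$
\int_X \hat\rho\,\nu=0, \qquad \mbox{where} \quad \nu:=\pi_*\{u,w\}=(u/u_0)\,\overline{(w/u_0)}\;\pi_*\{u_0,u_0\}.
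$$
By Lemma \ref{lemmaradon} we have $\nu=0$. Since $\pi_*\{u_0,u_0\}$ does not vanish and $X$ is irreducible, this implies $u=0$ or $w=0$.
\end{proof}

\section{Description of the singular hyperplane sections}

In this section we take $N_1=N_2=0$ and give a criterion that excludes $\mu_{n+1}=0$. The model to keep in mind is the quadratic Veronese variety: a quadric with an isolated singularity has a node. For surfaces, the special role of this variety with respect to singular hyperplane sections appears in Zak's paper \cite{Zak73}.

\begin{lemma} \label{lemmanodes}
Suppose that $\mu_{n+1}=0$. Let $x$ be an isolated singular point of a hyperplane section $X_h$. If $x$ is not a base point of $|2K_X+(n+1)L|$, it is a node.
\end{lemma}

\begin{proof}
Let $w$ be a section of $2K_X+(n+1)L$ with $w(x) \neq 0$. Since $\mu_{n+1}=0$, Lemma \ref{lemmaharmonic} shows that $w=\Phi|_E$ for a holomorphic form $\Phi$ with $D'\Phi=0$. Let $e \in \pi^{-1}(x) \cong \TT_x$ be the point such that $\sigma(e)=x$, and write $\Phi=\iota_v\Omega$ near $e$. Since $\Phi|_E$ does not vanish at $e$, the vector field $v$ is transverse to $E$ at this point.

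Choose $h_0 \in V$ not vanishing at $x$, and set $f:=(h/h_0)|_X$ and $g:=(h/h_0) \circ \sigma$. In a small analytic neighbourhood of $e$ consider
$$
\Sigma:=\{g=0,\ dg=0\} \subset Z, \qquad \Sigma_E:=\{g|_E=0,\ d(g|_E)=0\} \subset E.
$$
By Lemma \ref{lemmavertical} we have $v(g)=0$. Thus the flow of $v$ identifies a neighbourhood of $e$ with the product of an open subset of $E$ and a disc, and identifies $\Sigma$ with the product of $\Sigma_E$ and this disc.

Near $b(e)$ we use on $J$ the coordinates $(x_1,x_2,t)$, where $t:=h_0(y_2)/h_0(y_1)$. The function $1-t$ is an equation of $E$ near $e$, and outside $E$ we have
$$
g=\frac{f(x_1)-tf(x_2)}{1-t}.
$$
Differentiating the numerator we see that at a point of $\Sigma \setminus E$ both $x_1$ and $x_2$ are singular points of $X_h$. Since $x$ is an isolated singularity we get $x_1=x_2=x$. Thus $\dim (\Sigma \setminus E) \leq 1$, and the product structure gives $\dim \Sigma_E \leq 0$.

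A point of $E$ near $e$ is given by $z \in X$ and $\xi \in T_zX$, and its image under $\sigma$ is the point $z+\xi$ of the affine space $\{h_0 \neq 0\}$. Hence
$$
g|_E=f(z)+df_z(\xi).
$$
This shows that $\Sigma_E$ contains all the points $(x,\xi)$ near $e=(x,0)$ such that $\xi$ is in the kernel of the Hessian of $f$ at $x$. So this kernel is zero.
\end{proof}

\begin{lemma} \label{lemmacusp}
Suppose that $2K_X+nL$ is pseudoeffective. Then there exists a hyperplane section of $X$ having finitely many singular points, at least one of which is not a node.
\end{lemma}

\begin{proof}
Let $p \colon \Lambda \to X$ be the first projection and set $H:=\gamma^*\sO_{|L|}(1)$. By Lemma \ref{lemmadual} the morphism $\gamma$ is generically finite onto its image, so $H^{s-1}>0$. The Hessian of $h$ at $x$ is an element of $(S^2\Omega_X \otimes L)_x$ depending linearly on $h$. Its determinant is therefore a section of
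$$
p^*(2K_X+nL)+nH,
$$
and by Lemma \ref{lemmadual} this section is not zero. Let $R$ be its divisor. Since $H$ is nef and $p^*(2K_X+nL)$ is pseudoeffective we have
$$
R \cdot H^{s-2} \geq nH^{s-1}>0.
$$
Thus $\gamma(R)$ has dimension $s-2$. The union of the positive-dimensional fibres of $\gamma$ is a proper closed subset of $\Lambda$, so its image has dimension at most $s-3$. Hence there exists a point $[h] \in \gamma(R)$ whose fibre is finite, and $X_h$ has the required property.
\end{proof}

\begin{proposition} \label{propositionlimit}
Suppose that $2K_X+nL$ is pseudoeffective. Suppose also that no hyperplane section with finite singular locus is singular at a base point of $|2K_X+(n+1)L|$. Then $\mu_{n+1}$ is surjective for $N_1=N_2=0$.
\end{proposition}

\begin{proof}
Lemmas \ref{lemmanodes} and \ref{lemmacusp} show that $\mu_{n+1}$ is not zero. We conclude by Theorem \ref{theoremmult}.
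\end{proof}

\section{The adjunction mappings}

We begin with the range where the first part of Theorem \ref{theoremmult} is sufficient. The nef bundle in the statement is needed for the induction.

\begin{proposition} \label{propositiontwisted}
Let $P$ be a nef line bundle on $X$, and let $a$ be an integer such that $2a \geq n+1$. If $K_X+P+aL$ is nef, it is spanned.
\end{proposition}

\begin{proof}
Set $B:=K_X+P+aL$. If $a \geq n+1$, then $B$ is $0$-regular with respect to $L$ by Kodaira's theorem, so it is spanned \cite[Thm.1.8.5]{Laz04}. We argue by descending induction on $a$, for all $P$ at once. The bundle
$$
2B+L=K_X+(P+B)+(a+1)L
$$
is nef, and so is $P+B$. Thus $2B+L$ is spanned by the induction hypothesis. Since $2a+1 \geq n+2$, the map $\mu_{2a+1}$ for $N_1=N_2=P$ surjects onto $H^0(X,2B+L)$ by Theorem \ref{theoremmult}. In every summand of its source one of the indices $i_1,i_2$ is at most $a$. Hence for each $x \in X$ there are an integer $i \leq a$ and a section of $K_X+P+iL$ that does not vanish at $x$. Its product with a general section of $(a-i)L$ is a section of $B$ that does not vanish at $x$.
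\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremspanned}]
By Proposition \ref{propositiontwisted} we can suppose that $2a=n$. Set $A:=K_X+aL$. Then $2K_X+nL=2A$ is nef, and
$$
2K_X+(n+1)L=K_X+A+(a+1)L
$$
is spanned by Proposition \ref{propositiontwisted}. Thus $\mu_{n+1}$ is surjective by Proposition \ref{propositionlimit}. Since $n+1=2a+1$, we find for each $x \in X$ an integer $i \leq a$ and a section of $K_X+iL$ that does not vanish at $x$. As before this shows that $A$ is spanned.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremsecond}]
Set $A':=K_{X'}+(n-2)L'$; recall that it is nef and that $L'$ is ample. We have
\begin{equation} \label{eqnreduction}
K_X+iL \simeq r^*(K_{X'}+iL')+(n-1-i)F.
\end{equation}
Thus $H^0(X,K_X+iL)$ is a subspace of $H^0(X',K_{X'}+iL')$, and for $i \geq n$ its elements vanish on $r(F)$. By Proposition \ref{propositiontwisted} the nef bundle
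$$
r^*(2A'+L') \simeq K_X+r^*A'+(n-1)L
$$
is spanned, so $2A'+L'$ is spanned. Set $j:=2n-3$. Then
\begin{equation} \label{eqnfixed}
2K_X+jL \simeq r^*(2A'+L')+F,
\end{equation}
hence $H^0(X,2K_X+jL)=H^0(X',2A'+L')$.

We claim that $\mu_j$ is surjective for $N_1=N_2=0$. If $n \geq 5$ we have $j \geq n+2$, so Theorem \ref{theoremmult} applies. If $n=4$ we have $j=n+1$ and we check the conditions of Proposition \ref{propositionlimit}. The bundle $2K_X+4L$ is pseudoeffective by hypothesis, and by \eqref{eqnfixed} the base locus of $|2K_X+5L|$ is contained in $F$. Every component $F_0$ of $F$ is a linear $\PP^3$. If $X_h$ is singular at a point $x \in F_0$, then $h$ vanishes on $\TT_x \supset F_0$. Thus $X_h=F_0+D$ with $D$ effective. Since $D|_{F_0} \simeq \sO_{\PP^3}(2)$, the set $D \cap F_0$ has dimension at least two, and $X_h$ is singular along it. This proves the claim.

Let now $x' \in X'$. By the claim there are integers $i_1 \leq i_2$ with $i_1+i_2=2n-3$ and sections $s_k \in H^0(X,K_X+i_kL)$ which, seen as sections on $X'$, do not vanish at $x'$. Note that $i_1 \leq n-2$. If $x' \notin r(F)$, the product of $s_1$ with a general section of $(n-2-i_1)L$ is a section of $A'$ not vanishing at $x'$. If $x' \in r(F)$, then \eqref{eqnreduction} forces $i_2 \leq n-1$. Hence $i_1=n-2$, and $s_1$ is itself a section of $A'$.
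\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremveryample}]
The bundle $A$ is spanned by Theorem \ref{theoremspanned}. For $m_1,m_2 \geq 1$ we consider $\mu_{2a}$ with $N_k=(m_k-1)A$. We claim that it is surjective. If $2a \geq n+2$ this is the first part of Theorem \ref{theoremmult}. If $2a=n+1$, then $2K_X+(n+1)L=2A$ is nef, and $\mu_{2a}$ is not zero on the summand $i_1=i_2=a$. So the second part of Theorem \ref{theoremmult} applies. Thus in both cases we have
\begin{equation} \label{eqnproducts}
H^0\big(X,(m_1+m_2)A\big)=\sum_{|k|<a} H^0(X,m_1A-kL) \cdot H^0(X,m_2A+kL).
\end{equation}

If $A$ is not big, then $H^0(X,mA-kL)=0$ for all $m,k \geq 1$. Only the term $k=0$ remains in \eqref{eqnproducts}, which proves the third statement.

Let now $\xi \subset X$ be a subscheme of length two that is not separated by $|mA|$ for some $m \geq 1$. Since $mA$ is spanned, the image of $H^0(X,mA)$ in $H^0(\xi,mA|_\xi)$ is a line $\C t$, where $t$ generates $mA|_\xi$. Let $t' \in H^0(X,mA-kL)$ with $k \geq 1$. Since $kL$ is very ample, the restrictions to $\xi$ of the sections in $t' \cdot H^0(X,kL)$ form an $\sO_\xi$-submodule of $mA|_\xi$. This submodule is contained in $\C t$, which is not a submodule, so it is zero. Hence $t'|_\xi=0$. Now \eqref{eqnproducts} for $m_1=m_2=m$ shows that $H^0(X,2mA)$ restricts to the line $\C t^2$. So $\xi$ is not separated by $|2mA|$.

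By induction, a subscheme of length two that is separated by $|2^lA|$ for some $l$ is separated by $|A|$. For $l \gg 0$ the morphism defined by $|2^lA|$ has connected fibres, and it is an embedding if $A$ is ample. This proves the first two statements.
\end{proof}

\section{Examples} \label{sectionexamples}

We conclude with some well-known manifolds which show how far the statements can be improved. For the properties of the del Pezzo manifolds used below we refer to \cite{Fuj90}. Note that if $K_X+aL$ is ample but not spanned (resp.\ not very ample), the same holds on $X \times \PP^1$ for the polarisation $L \boxtimes \sO_{\PP^1}(3)$. So each example persists, with the same $a$, in all higher dimensions.

\begin{example} \label{examplequartic}
Let $n=2a$, and let $X \to \PP^n$ be a double cover branched along a smooth quartic. Denote by $H$ the pull-back of the hyperplane class. Then $-K_X \simeq (n-1)H$ and $L:=2H$ is very ample. The bundle $K_X+aL \simeq H$ is ample and defines the double cover. Thus the first two statements of Theorem \ref{theoremveryample} fail for all pairs $(n,a)$ such that $2a \leq n$. For $n=2$ this is one of the exceptions in Theorem \ref{theoremSV}.
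\end{example}

\begin{example} \label{examplesextic}
Let $X \subset \PP(1^n,2,3)$ be a general hypersurface of degree six and set $H:=\sO_X(1)$. Then $X$ is smooth of dimension $n$, we have $-K_X \simeq (n-1)H$, and $|H|$ has a base point. The bundle $2H$ is spanned and $3H$ is very ample.

If $n=3a$ and $L:=3H$, then $K_X+aL \simeq H$ is ample but not spanned. Thus Theorem \ref{theoremspanned} fails whenever $3a \leq n$. For $n=3$ this is the threefold of degree $27$ mentioned in the introduction, so the condition $n \geq 4$ in Theorem \ref{theoremsecond} is necessary.

If $n=2a$ and $L:=2H$, then again $K_X+aL \simeq H$. Thus in the limit case of Theorem \ref{theoremspanned} it is not enough to assume that $L$ is ample and spanned.
\end{example}

\begin{example} \label{exampleveronese}
Let $(X,L)=(\PP^n,\sO_{\PP^n}(2))$ with $n$ even, and let $N_1=N_2=0$. Then $2K_X+(n+1)L$ is trivial, while $K_X+iL$ has no sections for $i \leq n/2$. Hence $\mu_{n+1}$ is zero and not surjective, so both cases in the second part of Theorem \ref{theoremmult} occur. Here $2K_X+nL \simeq \sO_{\PP^n}(-2)$, which shows that the pseudoeffectivity in Proposition \ref{propositionlimit} is needed.
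\end{example}

\begin{thebibliography}{GKZ94}

\bibitem[BEL91]{BEL91}
A.~Bertram, L.~Ein and R.~Lazarsfeld, {\em Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. 4 (1991), 587--602.

\bibitem[BS95]{BS95}
M.~C. Beltrametti and A.~J. Sommese, {\em The adjunction theory of complex projective varieties}, de Gruyter Expositions in Mathematics 16, de Gruyter, 1995.

\bibitem[Dem12]{Dem12}
J.-P. Demailly, {\em Complex analytic and differential geometry}, online book, Institut Fourier, 2012.

\bibitem[Ein86]{Ein86}
L.~Ein, {\em Varieties with small dual varieties, I}, Invent. Math. 86 (1986), 63--74.

\bibitem[EL93a]{EL93a}
L.~Ein and R.~Lazarsfeld, {\em Global generation of pluricanonical and adjoint linear series on smooth projective threefolds}, J. Amer. Math. Soc. 6 (1993), 875--903.

\bibitem[EL93b]{EL93b}
L.~Ein and R.~Lazarsfeld, {\em Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. 111 (1993), 51--67.

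\bibitem[Eno93]{Eno93}
I.~Enoki, {\em Kawamata--Viehweg vanishing theorem for compact K\"ahler manifolds}, in: Einstein metrics and Yang--Mills connections, Lecture Notes in Pure and Appl. Math. 145, Dekker, 1993, 59--68.

\bibitem[FL81]{FL81}
W.~Fulton and R.~Lazarsfeld, {\em Connectivity and its applications in algebraic geometry}, in: Algebraic geometry (Chicago, 1980), Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem[Fuj90]{Fuj90}
T.~Fujita, {\em Classification theories of polarized varieties}, London Math. Soc. Lecture Note Series 155, Cambridge University Press, 1990.

\bibitem[GKZ94]{GKZ94}
I.~M. Gelfand, M.~M. Kapranov and A.~V. Zelevinsky, {\em Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Han26]{Han26}
J.~Han, {\em A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[Kaw97]{Kaw97}
Y.~Kawamata, {\em On Fujita's freeness conjecture for $3$-folds and $4$-folds}, Math. Ann. 308 (1997), 491--505.

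\bibitem[Laz04]{Laz04}
R.~Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Ope26]{Ope26}
OpenAI, {\em Fujita's freeness conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Som79]{Som79}
A.~J. Sommese, {\em Hyperplane sections of projective surfaces I. The adjunction mapping}, Duke Math. J. 46 (1979), 377--401.

\bibitem[Som97]{Som97}
A.~J. Sommese, {\em What we know about the second adjunction mapping}, Rend. Sem. Mat. Fis. Milano 67 (1997).

\bibitem[SV87]{SV87}
A.~J. Sommese and A.~Van de Ven, {\em On the adjunction mapping}, Math. Ann. 278 (1987), 593--603.

\bibitem[Tak95]{Tak95}
K.~Takegoshi, {\em Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms}, Math. Ann. 303 (1995), 389--416.

\bibitem[VdV79]{VdV79}
A.~Van de Ven, {\em On the $2$-connectedness of very ample divisors on a surface}, Duke Math. J. 46 (1979), 403--407.

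\bibitem[Zak73]{Zak73}
F.~L. Zak, {\em Surfaces with zero Lefschetz cycles}, Math. Notes 13 (1973), 520--525.

\end{thebibliography}

\end{document}
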